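\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Hypersymplectic Triples on ALE Four-Manifolds and Donaldson's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Donaldson \cite{D} proposed to study a four-manifold through triples of closed $2$-forms which span a positive definite subspace for the wedge product at every point. Such triples are called hypersymplectic. The K\"ahler forms of a hyperK\"ahler metric are the basic example, and he asked whether a closed hypersymplectic manifold must be hyperK\"ahler. In the form given by Fine--Yao \cite{FY}, the conjecture says that a normalized triple can be deformed to a hyperK\"ahler one without changing its three cohomology classes. Fine--He--Yao \cite{FHY} proved this for triples with a circle symmetry. A proof for all closed manifolds was recently given in \cite{OA1}.

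In this paper we settle the corresponding problem for asymptotically locally Euclidean (ALE) manifolds, whose end is modelled on $\C^2/\Gamma$ for a finite group $\Gamma\subset SU(2)$. The hyperK\"ahler metrics with such an end were constructed and classified by Kronheimer \cite{K1}\cite{K2}. They are the bubbles in non-collapsed degenerations of hyperK\"ahler metrics. We assume no symmetry and no rate of decay, and $\Gamma$ is arbitrary.

\begin{thm}(=Theorem \ref{main})
Let $\omega=(\omega_1,\omega_2,\omega_3)$ be a hypersymplectic triple on a connected four-manifold $X$ with one end, asymptotic in $C^0$ to the flat triple of $\C^2/\Gamma$. Then there is a smooth path of hypersymplectic triples on $X$, uniformly asymptotic to the flat triple and with constant cohomology classes, from $\omega$ to the hyperK\"ahler triple of one of Kronheimer's metrics.
\end{thm}

The periods of Kronheimer's metrics avoid a finite collection of walls. So part of the problem is to show that the open condition defining hypersymplectic triples already forces the same restriction.

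\begin{thm}(=Theorem \ref{periods})
Let $\omega$ be as above and let $\delta\in H_2(X;\Z)$ satisfy $\delta^2=-2$. Then the three integrals $\int_\delta\omega_i$ are not all zero.
\end{thm}

The diffeomorphism type of $X$ is known from the classification of symplectic fillings by Gromov \cite{G}, McDuff \cite{M1} and Ohta--Ono \cite{OO}, which involves one symplectic form at a time. To our knowledge the statement about triples is new even for $\R^4$. Gluing $X$ into a K3 surface does not reduce it to the closed case. Such a gluing is impossible when $b_2(X)>19$, and the deformation of \cite{OA1} would not be confined to $X$ in any case.

As in \cite{D}\cite{OA1}, we regard two of the forms as defining an almost complex structure $J$ which is tamed by the third. The proof in \cite{OA1} goes through a torus fibration, positive currents and a volume equation on collapsing fibres. We need none of these. We show that $X$ is foliated by $J$-holomorphic planes. These are Lagrangian for $\omega_1$, so they carry affine coordinates, and the coordinates define an integrable complex structure. The resulting holomorphic $2$-form is joined to $\omega_1+i\omega_2$ by a straight line, much as in the circle invariant case \cite{FHY}. Moreover, the Weyl group produces many such foliations, and inflating along all of them moves $[\omega_3]$ in any direction. This allows us to restore the periods by the method which McDuff \cite{M2} used to turn deformations into isotopies.

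\section*{Outline of the Paper}
Section \ref{s2} collects the linear algebra of triples and the known results on ALE manifolds. In Section \ref{s3} we compactify $X$, construct the foliations by planes and use them to control the periods. In Section \ref{s4} we deform $\omega_1+i\omega_2$ to the holomorphic volume form of a fixed affine surface. Section \ref{s5} contains the proof of the main theorem.

\section{Review of Hypersymplectic Manifolds}\label{s2}
\subsection{Triples and Almost Complex Structures}

\begin{definition}
A collection of $2$-forms $\omega_i$ on an oriented four-manifold is definite if the matrix $(\omega_i\wedge\omega_j)$ is positive definite at every point. A hypersymplectic triple is a definite triple of closed forms. It is hyperK\"ahler if $\omega_i\wedge\omega_j=\delta_{ij}\,\omega_1\wedge\omega_1$. We write $\Omega=\omega_1+i\omega_2$.
\end{definition}

The following facts are standard; see \cite{D} or \cite[Section 2]{OA1}. A definite pair $(\omega_1,\omega_2)$ determines an almost complex structure up to sign, whose anti-invariant $2$-forms are spanned by $\omega_1$ and $\omega_2$. A real $2$-plane is a complex line exactly when $\Omega$ vanishes on it. The triple $(\omega_1,\omega_2,\omega_3)$ is definite exactly when $\omega_3$ tames one of the two signs, and we always denote that one by $J$. In particular, for fixed $\Omega$ and $J$ the possible third forms make up a convex set. The $(2,0)$-form with real part $\omega_1$ trivializes the canonical bundle of $J$. If $\Omega$ is closed and $\Omega\wedge\Omega=0$, then $J$ is integrable.

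The second part of the next lemma is Thurston's argument \cite{Th}.

\begin{lem}\label{linear}
Let $\omega_1$ be a non-degenerate $2$-form on $\R^4$ and let $P$ be a Lagrangian plane.
\begin{enumerate}
\item The set of $2$-forms $\omega_2$ which vanish on $P$ and form a definite pair with $\omega_1$ has two components, and both are convex.
\item Let $\omega_2(\tau)$, $\tau\in[0,1]$, be a path in this set, and let $(\omega_1,\omega_2(0),\omega_3)$ be definite. Let $\theta$ be a $2$-form with kernel $P$ which is non-negative on the complex lines of $J(0)$. Then $(\omega_1,\omega_2(\tau),\omega_3+N\theta)$ is definite for all $\tau$ once $N$ is large. The bound on $N$ is locally uniform in the data.
\end{enumerate}
\end{lem}
\begin{proof}
Define $M\in\operatorname{End}(P)$ by $\omega_2(\cdot,v)=\omega_1(\cdot,Mv)$ for $v\in P$. It depends linearly on $\omega_2$, and $(\omega_2-c\,\omega_1)^2=\det(M-c)\,\omega_1^2$ for $c\in\R$. So the pair is definite exactly when $v\wedge Mv\neq0$ for all non-zero $v\in P$. Each sign of $v\wedge Mv$ is a convex condition.

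For the second part, $P$ is a complex line for every $J(\tau)$, and the orientations of $P$ and $\R^4/P$ do not depend on $\tau$. Hence $\theta$ is positive on all complex lines of $J(\tau)$ except $P$, on which $\omega_3$ is positive. The claim follows by compactness.
\end{proof}

\subsection{ALE Triples and Their Periods}

Let $(u,v)$ be the coordinates on $\C^2$ and $r$ the radius. The flat triple $\omega^\circ$ consists of the real and imaginary parts of $\Omega^\circ=du\wedge dv$ and the standard K\"ahler form. Let $\Gamma\subset SU(2)$ be finite and put $Y=\C^2/\Gamma$. Throughout the paper $X$ is a connected four-manifold, and the complement of a compact subset of $X$ is identified with $\{r>r_0\}\subset Y$. Norms on the end are Euclidean.

\begin{definition}
An ALE triple is a hypersymplectic triple $\omega$ on $X$ with $|\omega-\omega^\circ|\to0$ as $r\to\infty$. An ALE path is a smooth path $\omega(\tau)$, $\tau\in[0,1]$, of such triples for which the convergence is uniform in $\tau$. A triple or a path is flat at infinity if it equals $\omega^\circ$ outside one compact set. The period of $\omega$ is the class $[\omega]\in H^2(X;\R^3)$.
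\end{definition}

We concatenate paths smoothly by reparametrizing them near their ends.

\begin{rmk}\label{rotation}
A constant rotation of the three forms $\omega^\circ_i$ is induced by an isometry of $\C^2$ which commutes with $SU(2)$. So we may rotate an ALE triple by any element of $SO(3)$, provided that we change the identification of the end accordingly. In particular, the three forms can be permuted cyclically.
\end{rmk}

\begin{lem}\label{truncate}
For every ALE path $\omega(\tau)$ there is a path $\omega^\flat(\tau)$, flat at infinity, such that for each $\tau$ the segment from $\omega(\tau)$ to $\omega^\flat(\tau)$ is an ALE path with constant period. A component which is already flat at infinity is left unchanged.
\end{lem}
\begin{proof}
Put $\sigma=\omega(\tau)-\omega^\circ$ on $\{r\geq r_1\}$, with $r_1$ large. Since $H^2(S^3/\Gamma;\R)=0$, the restriction of $\sigma$ to $\{r=r_1\}$ has a primitive depending linearly on $\sigma$. Integrating $\iota_{\partial_r}\sigma$ along rays extends it to a primitive $\beta$ of $\sigma$ with $|\beta|=o(r)$, uniformly in $\tau$. Let $\chi$ vanish on $[0,1]$ and equal $1$ on $[2,\infty)$. The exact form $d(\chi(r/\rho)\beta)$ is supported in $\{r\geq\rho\}$, and its $C^0$-norm tends to zero as $\rho\to\infty$. Subtract it from $\omega(\tau)$, with $\rho$ large.
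\end{proof}

We call $\omega^\flat$ a truncation. If $\omega$ is flat at infinity, then the part of $(X,\omega_3)$ inside a large level set of $r$ is a strong symplectic filling of the standard contact structure on $S^3/\Gamma$. It is minimal, because $c_1=0$. Thus the following theorem applies.

\begin{thm}\label{topology}\cite{G}\cite{M1}\cite{OO}
A minimal strong symplectic filling of $S^3/\Gamma$ is diffeomorphic to the region $\{r\leq1\}$ in the minimal resolution of $Y$.
\end{thm}

So $X$ is simply connected. The lattice $Q=H_2(X;\Z)$ is zero if $\Gamma$ is trivial, and is otherwise an irreducible negative definite root lattice of type $A$, $D$ or $E$. The roots are the classes of square $-2$. The Weyl group $\mathcal W$ acts transitively on the roots and irreducibly on $Q\otimes\R$. We call $p\in H^2(X;\R^3)$ regular if $p(\delta)\neq0$ for every root $\delta$. The regular classes are the complement of finitely many subspaces of codimension three, so they form a connected set.

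\begin{lem}\label{compact}
Let $\omega$ be an ALE triple. The class of an irreducible compact $J$-holomorphic curve in $X$ is a root $\delta$ with $\int_\delta\Omega=0$ and $\int_\delta\omega_3>0$.
\end{lem}
\begin{proof}
The form $\Omega$ vanishes on the curve and $\omega_3$ is positive on it. So $\delta\neq0$, and $\delta^2\leq-2$. The adjunction inequality gives $\delta^2\geq-2$.
\end{proof}

We will use Kronheimer's construction in the following form. The second sentence expresses that his quotients form a smooth family, with uniform asymptotics over compact sets of parameters.

\begin{thm}\label{kronheimer}\cite[Theorem 1.1 and Section 3]{K1}
Let $X_\Gamma$ be the smooth manifold underlying the minimal resolution of $Y$. Every regular class in $H^2(X_\Gamma;\R^3)$ is the period of a hyperK\"ahler ALE triple on $X_\Gamma$. Starting from any one of these triples, a smooth path of regular classes lifts to an ALE path of such triples.
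\end{thm}

\section{Holomorphic Planes in ALE Manifolds}\label{s3}

In this section and the next, $\Gamma$ is non-trivial. We use positivity of intersections and the adjunction inequality for $J$-holomorphic curves \cite{MS} without further comment.

\subsection{Compactification}\label{s31}

If $\Gamma$ is not cyclic, it contains $-1$, and we put $(a,a')=(\frac12,\frac12)$. If $\Gamma$ is cyclic of order $n$, we take it to be diagonal and put $(a,a')=(\frac1n,\frac{n-1}n)$. In both cases
\[
\lambda\cdot(u,v)=(\lambda^au,\lambda^{a'}v)
\]
is a well-defined $\C^*$-action on $Y$, for which $\Omega^\circ$ has weight one. Adding a point at infinity to each non-zero orbit gives an orbifold $\bar Y=Y\cup D$, where $D=(Y\setminus0)/\C^*$ is an orbifold sphere.

Choose a holomorphic slice $\zeta\mapsto(g(\zeta),h(\zeta))$ to an orbit and write
\begin{equation}\label{chart}
(u,v)=\big(s^ag(\zeta),\,s^{a'}h(\zeta)\big),\qquad t=1/s.
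\end{equation}
Then $(\zeta,t)$ is a uniformizing chart of $\bar Y$ in which $D=\{t=0\}$. We can parametrize the slice so that
\begin{equation}\label{darboux}
\Omega^\circ=d\zeta\wedge ds .
\end{equation}
In particular, an isotropy group of order $m$ acts by $(\zeta,t)\mapsto(\epsilon\zeta,\epsilon t)$ with $\epsilon^m=1$, and the normal bundle $\mathcal N$ of $D$ is isomorphic to its orbifold tangent bundle.

\begin{lem}\label{decay}
\begin{enumerate}
\item A $2$-form which is smooth on $\bar Y$ near $D$ tends to zero as $r\to\infty$.
\item Let $\Psi(\zeta,t)=(\zeta',t')$ be smooth, where $\zeta'-\zeta$ vanishes on $D$ and $t'-t$ vanishes to second order on $D$. Then $\Psi^*\omega^\circ-\omega^\circ\to0$ as $t\to0$, locally uniformly in $\zeta$.
\end{enumerate}
Both statements hold uniformly in compact smooth families.
\end{lem}
\begin{proof}
By (\ref{chart}), the forms $d\zeta$ and $dt/t$ are bounded combinations of $t^a\,du$ and $t^{a'}dv$. So their norms tend to zero, which proves the first part. For the second, we have $\Psi^*u-u=t^{-a}e$ with $e=(t'/t)^{-a}g(\zeta')-g(\zeta)$. The function $e$ and its derivatives along $\partial_\zeta$, $t\partial_t$ and their conjugates are $O(|t|)$. As $a<1$, it follows that $\Psi^*du-du\to0$. The same argument applies to $dv$.
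\end{proof}

For non-cyclic $\Gamma$, the sphere $D$ has $\ell=3$ orbifold points, whose orders $(m_1,m_2,m_3)$ are $(2,2,k)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. For cyclic $\Gamma$ we put $\ell=1$ and mark the orbit $u=0$. It has order $m_1=n-1$, and there are no other orbifold points. (For $n=2$ the marked point is smooth.) Blowing up the origin of the uniformizing chart replaces the $j$-th marked point by a smooth rational curve $R_j$ and resolves the singularity there. Let $S$ be the proper transform of $D$.

Now let $\omega$ be flat at infinity. We write
\[
\bar X=X\cup D,\qquad \hat X=X\cup S\cup R_1\cup\dots\cup R_\ell,
\]
and call $S$ and the $R_j$ the boundary curves. The almost complex structure $J$ extends to the closed manifold $\hat X$ and is integrable near the boundary curves. Near $R_j\setminus S$ we have the coordinates $z=\zeta s\in\C$ and $\eta=t^{m_j}$, in which $R_j=\{\eta=0\}$ and
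\begin{equation}\label{residue}
\Omega=\frac1{m_j}\,\frac{d\eta}{\eta}\wedge dz .
\end{equation}
Together with (\ref{darboux}), this determines the canonical class $K$ of $\hat X$. We get
\begin{equation}\label{numbers}
S^2=2-\ell,\quad R_j^2=-m_j,\quad S\cdot R_j=1,\quad K=-2S-\sum_jR_j .
\end{equation}
The rational class $H=S+\sum_jR_j/m_j$ satisfies
\[
H\cdot R_j=0,\qquad H\cdot S=H^2=2-\sum_j\Big(1-\frac1{m_j}\Big)>0 .
\]
So $H$ is non-negative on every $J$-holomorphic curve. The orthogonal complement of the boundary curves in $H_2(\hat X;\Z)$ is $Q$. Hence $b^+(\hat X)=1$, and also $b_1(\hat X)=0$. The reflections in the roots define an action of $\mathcal W$ on $H_2(\hat X;\Z)$ which fixes the boundary curves.

\begin{lem}\label{tamed}
Some symplectic form on $\hat X$ tames $J$.
\end{lem}
\begin{proof}
The boundary curves support an ample divisor with positive coefficients on the blow-up of $\bar Y$. So a neighborhood of them carries a K\"ahler form $dd^c\rho$, where $\rho\to+\infty$ along the boundary curves. Take $c$ large and a convex function $\chi$ which is constant below $c$ and is the identity above $c+1$. Then $\kappa=dd^c\chi(\rho)$ is a closed form on $\hat X$, non-negative on complex lines and positive where $\rho\geq c+1$. Since $\omega_3$ is exact on the end, there is a closed compactly supported form $\tilde\omega_3$ on $X$ which equals $\omega_3$ outside $\{\rho>c+2\}$. The form $\tilde\omega_3+N\kappa$ tames $J$ for large $N$.
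\end{proof}

By a $J$-divisor we mean a finite sum of irreducible closed $J$-holomorphic curves with positive integer multiplicities. Our source of curves is the following well-known consequence of the Seiberg--Witten wall-crossing formula and Taubes' theorem.

\begin{thm}\label{taubes}\cite{KM}\cite{LL1}\cite{T}\cite{LL2}
Let $J$ be a tamed almost complex structure on a closed four-manifold with $b^+=1$ and $b_1=0$. Let $e$ be an integral class with $e^2-K\cdot e=2d\geq0$. Then one of the two classes $e$ and $K-e$ has the following property: through any $d$ points there passes a $J$-divisor in that class.
\end{thm}

The references work with compatible $J$. One passes to tamed $J$ by the deformation invariance of the Gromov invariants and Gromov compactness; alternatively, a tamed $J$ is compatible by \cite{OA2}. On $\hat X$ we have $K\cdot H=-2H^2<0$. So if $e\cdot H\geq0$, then $K-e$ contains no $J$-divisor, and the conclusion holds for $e$.

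\subsection{Exceptional Spheres and Periods}

Let $m$ be the largest of the $m_j$, and let $R$ be a curve $R_j$ with $m_j=m$.

\begin{lem}\label{lattice}
There are pairwise orthogonal classes $G_1,\dots,G_k\in H_2(\hat X;\Z)$, with $k\geq\max(m,2)$, such that $G_i^2=-1$, $G_i\cdot R=1$ and $G_i$ is orthogonal to the other boundary curves.
\end{lem}
\begin{proof}
Suppose that $\Gamma$ is cyclic. Then $S$ is a symplectic sphere of square one. By McDuff's theorem \cite{M1}, $\hat X$ is a symplectic blow-up of $\PP^2$ in which $S$ is a line. Let $G_1,\dots,G_k$ be the exceptional classes. Comparing $K=-3S+\sum G_i$ with (\ref{numbers}) gives $R=S-\sum G_i$. Since $R^2=-m$, we have $k=m+1$.

Suppose that $\Gamma$ is not cyclic, and consider first the minimal resolution $X_\Gamma$. Its exceptional set is star-shaped, and the $j$-th arm is a chain of $m_j-1$ curves of square $-2$. The closure in $\hat X_\Gamma$ of the $j$-th special $\C^*$-orbit is a $(-1)$-curve joining $R_j$ to the tip of that arm \cite{OW}. For $R_j=R$, call this curve $G_1$, and number the chain $E_1,\dots,E_{m-1}$ starting from the tip. The classes $G_i=G_1+E_1+\dots+E_{i-1}$, $1\leq i\leq m$, have the required properties, and $m\geq2$.

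It remains to find an isometry $H^2(\hat X_\Gamma;\Z)\to H^2(\hat X;\Z)$ matching the boundary curves. By the Mayer--Vietoris sequence, a class on $\hat X$ is a pair of classes, one on $X$ and one on a neighborhood of the boundary curves, which agree in $H^2(S^3/\Gamma;\Z)=\operatorname{Hom}(\Gamma,\mathbb Q/\Z)$. So it is enough to choose the diffeomorphism of Theorem \ref{topology} to act trivially on this group. A priori it acts through an automorphism of $\Gamma$. The resulting action on characters is
\begin{itemize}
\item trivial for $E_7$ and $E_8$;
\item $\pm1$ for $E_6$, and for $D_n$ with $n$ odd;
\item a permutation of the three non-trivial characters for $D_4$;
\item a permutation fixing the character with cyclic kernel for $D_n$ with $n\geq6$ even.
\end{itemize}
Each of these is induced by the normalizer of $\Gamma$ in $SU(2)$, which is the binary octahedral group for $D_4$ and $E_6$, and the binary dihedral group of twice the order for $D_n$ with $n\geq5$. The normalizer acts on $X_\Gamma$, so we can compose the diffeomorphism with a suitable element of it.
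\end{proof}

\begin{prop}\label{exceptional}
Assume that $\omega$ is flat at infinity and that $X$ contains no compact $J$-holomorphic curve. Then every class $wG_i$, $w\in\mathcal W$, is represented by an embedded $J$-holomorphic sphere.
\end{prop}
\begin{proof}
Put $G=wG_i$. We have $G^2=K\cdot G=-1$ and $G\cdot H=1/m$. By Theorem \ref{taubes},
\[
G=\sum_\nu n_\nu\Sigma_\nu+n_SS+\sum_jn'_jR_j ,
\]
where the $\Sigma_\nu$ are irreducible curves other than the boundary curves, $n_\nu>0$ and $n_S,n'_j\geq0$. At least one $\Sigma_\nu$ occurs, because $G$ pairs non-trivially with the root $w(G_i-G_{i'})$ for $i'\neq i$. Each $\Sigma_\nu$ meets a boundary curve by hypothesis, so $\Sigma_\nu\cdot H\geq1/m$. Pairing with $H$ now shows that there is exactly one curve $\Sigma$, that it has multiplicity one, and that $n_S=0$. Pairing with $S$ gives $0=\Sigma\cdot S+\sum n'_j$, so all $n'_j$ vanish. By adjunction, $\Sigma$ is an embedded sphere.
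\end{proof}

We can now compute periods by a residue, as one does for rational surfaces with an anticanonical divisor \cite{Lo}.

\begin{thm}\label{periods}
The period of an ALE triple is regular.
\end{thm}
\begin{proof}
We may assume that $\omega$ is flat at infinity. Rotate it so that no non-zero vector $\int_\delta\omega$, with $\delta$ a root, lies on the third axis. By Lemma \ref{compact}, there are then no compact $J$-holomorphic curves in $X$.

Any root can be written as $\delta=wG_1-wG_2$. By Proposition \ref{exceptional}, the classes $wG_1$ and $wG_2$ are represented by disjoint $J$-holomorphic spheres. Each meets the boundary only at one point of $R\setminus S$, and does so transversally. These two points have different coordinates $z_1\neq z_2$. Remove small discs around them, and join the two spheres by a thin tube over a path from $z_1$ to $z_2$ in $R\setminus S$. This gives a cycle in $X$ representing $\delta$. Since $\Omega$ vanishes on both spheres, shrinking the tube and using (\ref{residue}) gives
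\[
\int_\delta\Omega=\pm\frac{2\pi i}{m}(z_1-z_2)\neq0 .\qedhere
\]
\end{proof}

\subsection{Rulings}

Let $F_0=R+G_1+\dots+G_m$. Every class $F\in\mathcal WF_0$ satisfies
\[
F^2=0,\qquad F\cdot S=1,\qquad F\cdot R_j=0,\qquad K\cdot F=-2 .
\]
Write $S^*=S\setminus\bigcup_jR_j$.

\begin{prop}\label{ruling}
Under the assumptions of Proposition \ref{exceptional}, let $F\in\mathcal WF_0$. Then $\hat X$ is the disjoint union of the following $J$-divisors of class $F$:
\begin{enumerate}
\item for each $b\in S^*$, an embedded sphere $L_b$, which meets the boundary curves only at $b$ and is transverse to $S$;
\item for each $j$, a divisor $\Theta_j$ consisting of $R_j$ and $m_j$ disjoint embedded $(-1)$-spheres, each of which meets the boundary curves in one transverse point of $R_j\setminus S$.
\end{enumerate}
The projection $\pi:\hat X\to S$ along these divisors is a smooth sphere bundle over $S^*$.
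\end{prop}
\begin{proof}
By Proposition \ref{exceptional}, $F=R+wG_1+\dots+wG_m$ is represented by a $J$-divisor, and it is orthogonal to each component of that divisor. So $F$ is non-negative on all $J$-holomorphic curves. By Theorem \ref{taubes}, every point of $\hat X$ lies on a $J$-divisor $\Theta$ of class $F$. Each component $\Sigma$ of $\Theta$ has $F\cdot\Sigma=0$. Hence $\Sigma\neq S$. As $b^+=1$, either $\Sigma^2<0$ or the class of $\Sigma$ is proportional to $F$. If $\Sigma$ is not a boundary curve, then
\begin{equation}\label{adj}
\Sigma^2+2\ \geq\ -K\cdot\Sigma\ =\ 2\,\Sigma\cdot S+\sum_j\Sigma\cdot R_j\ \geq\ 1 .
\end{equation}

Exactly one component of $\Theta$ meets $S$. It has multiplicity one and intersection number one with $S$. If it is not a boundary curve, then its square is non-negative by (\ref{adj}), so its class is $F$. It is then all of $\Theta$, and it is an embedded sphere disjoint from the $R_j$. This gives the spheres $L_b$.

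Otherwise that component is some $R_j$. This case does occur for each $j$, by taking $\Theta$ through $R_j\cap S$. The remaining components miss $S$, so they have negative square. By (\ref{adj}) they are embedded $(-1)$-spheres meeting the boundary once. Two of them, $\Sigma$ and $\Sigma'$, are disjoint: otherwise $\Sigma+\Sigma'$ would have non-negative square and so be a positive multiple of $F$, although it is orthogonal to $S$. The equation $\Theta\cdot\Sigma=0$ now says that the multiplicity of $\Sigma$ is $\Sigma\cdot R_j$, so both equal one. The equation $\Theta\cdot R_j=0$ says that there are $m_j$ such spheres.

Two of these divisors which meet must coincide, because they are connected and each component of one has intersection number zero with the other. Finally, an embedded sphere of square zero is automatically regular, and its deformations foliate a neighborhood smoothly \cite{M1}\cite{HLS}. This proves the last statement.
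\end{proof}

In particular, $L_b\cap X$ is a plane, and $X$ is the union of these planes and finitely many planes contained in the $\Theta_j$.

\subsection{Changing the Periods}

\begin{lem}\label{anyclass}
Under the assumptions of Proposition \ref{exceptional}, every class in $H^2(X;\R)$ contains a form which tames $J$ and equals $\omega_3^\circ$ outside a compact set.
\end{lem}
\begin{proof}
Let $\sigma\geq0$ be a $2$-form of integral one with compact support in $S^*$. Let $\pi_w$ be the projection associated with the class $wF_0$. The closed form $\pi_w^*\sigma$ is smooth on $\bar X$ and non-negative on complex lines. Its class on $X$ is $w\lambda$, where $\lambda$ is the orthogonal projection of $F_0$ to $Q\otimes\R\cong H^2(X;\R)$. We have $F_0=H/H^2+\lambda$, so $\lambda^2=-1/H^2\neq0$. Therefore the vectors $w\lambda$ span $H^2(X;\R)$ and add up to zero. It follows that every class is represented by a form
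\[
\omega_3+\sum_{w\in\mathcal W}c_w\,\pi_w^*\sigma,\qquad c_w\geq0 .
\]
This form tames $J$, and it is asymptotic to $\omega_3^\circ$ by Lemma \ref{decay}. Now apply Lemma \ref{truncate}.
\end{proof}

\begin{prop}\label{correct}
If two ALE triples with the same period are joined by an ALE path, then they are joined by an ALE path with constant period.
\end{prop}
\begin{proof}
By Lemma \ref{truncate}, we may assume that the given path $\omega(\tau)$ is flat at infinity. The common period $p=(p_1,p_2,p_3)$ of its ends is regular. After a rotation, each $p_i$ is non-zero on every root.

Every real class on $X$ has a compactly supported representative, and the equation $\int_\delta\Omega=0$ has real codimension two. So we can perturb the path away from its ends, by small compactly supported closed forms, to arrange that $\int_\delta\Omega(\tau)\neq0$ for all $\tau$ and all roots $\delta$. By Lemmas \ref{compact} and \ref{anyclass}, each $J(\tau)$ is then tamed by a form of class $p_3$ which is flat at infinity. The same form tames $J(\tau')$ for $\tau'$ near $\tau$. A finite partition of unity on $[0,1]$ combines these forms into a smooth path of third forms of class $p_3$, with the given values at $\tau=0,1$.

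We may thus assume that $[\omega_3(\tau)]=p_3$. Since $p_3$ is non-zero on every root, an almost complex structure defined by a pair containing $\omega_3(\tau)$ has no compact curves. So, by Remark \ref{rotation}, the same argument replaces $\omega_2(\tau)$ by a path of class $p_2$, keeping the other two forms. It then replaces $\omega_1(\tau)$ by a path of class $p_1$.
\end{proof}

\section{Deformation to a Holomorphic Symplectic Form}\label{s4}

In this section $\omega$ is flat at infinity and $[\omega_1]$ is non-zero on every root. We fix a class $F\in\mathcal WF_0$. In the first two subsections $\omega_1$ does not change, so Lemma \ref{compact} excludes compact curves in $X$ at every stage. We allow the other periods to vary.

\subsection{Local Model near the Singular Fibres}

\begin{lem}\label{local}
There is a path starting at $\omega$, flat at infinity and with $\omega_1$ constant, at whose end the divisors $\Theta_j$ are still holomorphic and $\Omega\wedge\Omega=0$ near them.
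\end{lem}
\begin{proof}
Nothing needs to be done near $R_j$. The $(-1)$-spheres are disjoint, so we treat them one at a time. Let $\Sigma$ be the intersection of one of them with $X$. It is a properly embedded plane with a complex structure.

Choose a compact annulus in $\Sigma$ around the puncture, so far out that $\omega$ is flat near the annulus and beyond it. Near the annulus, let $\xi$ be a holomorphic function which restricts to a coordinate on $\Sigma$. There is a holomorphic function $\xi'$ vanishing on $\Sigma$ with $\Omega=d\xi\wedge d\xi'$. This identifies a neighborhood of the annulus with a neighborhood of the zero section in its holomorphic cotangent bundle. By the relative form of Weinstein's neighborhood theorem \cite{W}, the identification extends over the disc enclosed by the annulus, in such a way that $\omega_1$ is the real part of the canonical holomorphic $2$-form. Let $\omega_2'$ be the imaginary part of that form, continued by $\omega_2$ beyond the annulus.

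The closed form $\omega_2'-\omega_2$ pulls back to zero on $\Sigma$. Integration in the normal direction gives a primitive $\alpha$ which vanishes at the points of $\Sigma$ and is supported over a compact disc in $\Sigma$. Let $y_1,y_2$ be oriented normal coordinates along $\Sigma$, and let $\chi\geq0$ be a compactly supported function on $\Sigma$ which equals one on that disc. The form $\gamma=\chi\,y_1dy_2$ also vanishes at the points of $\Sigma$, and $d\gamma=\chi\,dy_1\wedge dy_2$ there.

Along $\Sigma$, the forms $\omega_2$ and $\omega_2'$ lie in the same component in Lemma \ref{linear}(1), because they agree near infinity. Let $\beta_\tau$ be the path of triples of $1$-forms which moves along a segment from $0$ to $(0,0,N\gamma)$, and then along a segment to $(0,\alpha,N\gamma)$. By Lemma \ref{linear}, for large $N$ all the triples $\omega+d\beta_\tau$ are definite along $\Sigma$, and hence near $\Sigma$.

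It remains to cut this path off, which is an instance of Gromov's local flexibility lemma (see \cite{BH}). Let $\varrho$ be the distance to $\Sigma$. For any $\varepsilon>0$ there is a function $h$ of $\varrho$ with values in $[0,1]$, equal to $1$ near $\Sigma$ and to $0$ for $\varrho\geq\varepsilon$, such that $|dh|\leq\varepsilon/\varrho$. Define $\tilde\beta_\tau(x)=\beta_{\tau h(x)}(x)$. Since $|\partial_\tau\beta_\tau|=O(\varrho)$, we have
\[
d\tilde\beta_\tau(x)=(d\beta_{\tau'})(x)\big|_{\tau'=\tau h(x)}+O(\varepsilon).
\]
For small $\varepsilon$, the path $\omega+d\tilde\beta_\tau$ has the required properties.
\end{proof}

Replace $\omega$ by the end of this path, and let $\pi$ be its ruling of class $F$. The singular fibres are still the $\Theta_j$. Near $\Theta_j$ the structure $J$ is integrable, and $\Omega$ is a meromorphic $2$-form. Contracting the $(-1)$-spheres turns $\Theta_j$ into a smooth rational curve of square zero, which moves in a holomorphic fibration \cite{Ko}. The nearby fibres have class $F$, so they are the spheres $L_b$. Hence $\pi$ is holomorphic over a disc around each point $R_j\cap S$.

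\subsection{Affine Coordinates on the Regular Fibres}

The planes $L_b\cap X$ are Lagrangian for $\omega_1$, so they carry the usual affine structure of the leaves of a Lagrangian foliation \cite{W}. We need its behavior at infinity.

\begin{lem}\label{affine}
Let $U\subset S^*$ be a disc covered by a chart $(\zeta,t)$ as in (\ref{darboux}), and regard $b=\zeta\circ\pi$ as a function on $\pi^{-1}(U)$. There is a smooth function $W:\pi^{-1}(U)\cap X\to\C$ such that:
\begin{enumerate}
\item $(b,W)$ is a diffeomorphism onto $U\times\C$;
\item $W-s$ extends smoothly across $S$ and vanishes on $S$;
\item $db\wedge dW-\Omega$ extends smoothly across $S$ and pulls back to zero on $S$;
\item $\omega_1=\re(db\wedge dW)$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $b=x+iy$. The form $\Omega$ is closed and vanishes on every fibre. So $\iota_{\partial_x}\Omega$ and $\iota_{\partial_y}\Omega$ restrict to closed $1$-forms on each plane $L_b\cap X$, and the restrictions do not depend on the lifts of $\partial_x$ and $\partial_y$. Being closed forms on a plane, they are exact.

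Near $S$ the sphere $L_b$ is a graph
\[
\zeta=\phi(b,t)=b+c_1(b)t+c_2(b)t^2+\cdots,
\]
where $\phi$ is smooth, and holomorphic in $t$. In the coordinates $(b,t)$,
\begin{equation}\label{expand}
\Omega=(\partial_x\phi\,dx+\partial_y\phi\,dy)\wedge ds .
\end{equation}
The two $1$-forms above are $\partial_x\phi\,ds$ and $\partial_y\phi\,ds$. Their residues at $t=0$ vanish by exactness, so $c_1$ is constant. Hence $\partial_x\phi-1$ and $\partial_y\phi-i$ are both $t^2$ times a smooth function which is holomorphic in $t$.

Define $W=W_1+iW_2$ on each fibre by
\[
dW_1=\iota_{\partial_x}\omega_1,\qquad dW_2=-\iota_{\partial_y}\omega_1 .
\]
The expansion shows that there is a unique choice of the constants of integration for which (2) holds. Statement (3) follows from (2) and (\ref{expand}), since $t^2ds=-dt$. On each plane, $W$ is a local diffeomorphism because $\omega_1$ is non-degenerate, and it is proper by (2). This proves (1).

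Finally, $\re(db\wedge dW)=dx\wedge dW_1-dy\wedge dW_2$. By the definition of $W$, the difference between this form and $\omega_1$ is a multiple of $dx\wedge dy$. It is closed, so it is pulled back from $U$. By (3) it is zero.
\end{proof}

\begin{prop}\label{integrable}
There is a complex structure $J'$ on $\hat X$ and a nowhere vanishing $J'$-holomorphic $2$-form $\Omega'$ on $X$ with the following properties.
\begin{enumerate}
\item The map $\pi$ is $J'$-holomorphic, and $J'=J$ near the $\Theta_j$. The sphere $S$ is $J'$-holomorphic, with the same complex structure and holomorphic normal bundle as before.
\item We have $\re\Omega'=\omega_1$, and $\Omega'-\Omega$ extends smoothly to $\bar X$.
\item An ALE path joins $\omega$ to a triple $(\re\Omega',\im\Omega',\omega_3')$.
\end{enumerate}
\end{prop}
\begin{proof}
Over a disc $U$ as in Lemma \ref{affine}, put $\Omega'=db\wedge dW$. This is the only closed form which has real part $\omega_1$, satisfies $\Omega'\wedge db=0$, and has property (3) of that lemma. Indeed, the difference of two such forms is purely imaginary and divisible by $db$, so it is a multiple of $dx\wedge dy$. It then vanishes as at the end of the previous proof. These conditions do not depend on the chart, so $\Omega'$ is defined over all of $S^*$. Near $\Theta_j$ the form $\Omega$ itself satisfies them, so $\Omega'=\Omega$ there. Thus $\Omega'$ is defined on $X$, and (2) holds.

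The functions $(b,W)$ are holomorphic coordinates for the complex structure $J'$ defined by $\Omega'$. Near $S$ the function
\[
1/W=t\,\big(1+t(W-s)\big)^{-1}
\]
is smooth, and it has the same differential as $t$ along $S$. So the charts $(b,1/W)$ extend $J'$ over $S$, and (1) follows.

The forms $\omega_2$ and $\im\Omega'$ both vanish on the fibres. They are asymptotic to each other by Lemma \ref{decay}, so they lie in the same component in Lemma \ref{linear}(1). Hence $\Omega(\tau)=(1-\tau)\Omega+\tau\Omega'$ is a path of definite pairs. Outside a compact set, $\omega_3$ tames all the $J(\tau)$. Choose a $2$-form $\sigma\geq0$ with compact support in $S^*$ which is positive on the closure of $\pi(\{\Omega'\neq\Omega\})$. The form $\pi^*\sigma$ is non-negative on the complex lines of every $J(\tau)$, and it tends to zero at infinity. By Lemma \ref{linear}(2), the form $\omega_3'=\omega_3+N\pi^*\sigma$ tames all the $J(\tau)$ on $X$ when $N$ is large. We first move $\omega_3$ linearly to $\omega_3'$, and then follow $\Omega(\tau)$.
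\end{proof}

\subsection{Identification with an Affine Surface}

Write $\C[u,v]^\Gamma=\C[x_1,x_2,x_3]/(f)$, where the $x_i$ and $f$ are homogeneous for the $\C^*$-action of Section \ref{s31}, of positive weights $d_i$ and $d$. We scale $f$ so that $\Omega^\circ$ is the Poincar\'e residue of $dx_1dx_2dx_3/f$. Let $V$ be the vector space of polynomials whose monomials have weight less than $d$. For $g\in V$, put
\[
X_g=\{f+g=0\}\subset\C^3 ,
\]
and let $\Omega_g$ be the residue of $dx_1dx_2dx_3/(f+g)$.

The closure $\bar X_g$ in the orbifold $\PP(d_1,d_2,d_3,1)$ is $X_g\cup D$. It is a smooth orbifold along $D$, and the normal bundle of $D$ is $\mathcal N$ for every $g$. The form $\Omega_g$ has a double pole along $D$, whose leading coefficient does not depend on $g$. The set $V^*$ of those $g$ for which $X_g$ is smooth is Zariski open and contains $g=1$. So it is connected.

The next lemma is a standard argument from Pinkham's theory of deformations of negative weight \cite{P}.

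\begin{lem}\label{pinkham}
For some $g\in V^*$ there is an isomorphism of complex orbifolds $(\bar X,J')\to\bar X_g$ which is the identity on $D$ and on $\mathcal N$, and which pulls $\Omega_g$ back to $\Omega'$.
\end{lem}
\begin{proof}
Since $J'=J$ near the $R_j$, the structure $J'$ makes $\bar X$ a complex orbifold, in which $D$ has normal bundle $\mathcal N$. Its resolution $\hat X$ is ruled over a sphere, so $H^1(\bar X,\mathcal O)=0$.

The group $H^i(D,\mathcal N^k)$ is the part of weight $k$ of $H^i(\C^2\setminus0,\mathcal O)^\Gamma$. For $i=1$ only negative weights occur. Induction with the exact sequences
\[
0\to\mathcal O((k-1)D)\to\mathcal O(kD)\to\mathcal N^k\to0
\]
shows that $H^1(\bar X,\mathcal O(kD))=0$, and that $H^0(\bar X,\mathcal O(kD))\to H^0(D,\mathcal N^k)$ is onto, for all $k\geq0$. Let $\mathcal R=\bigoplus_{k\geq0}H^0(\bar X,\mathcal O(kD))$, and let $x_0\in\mathcal R_1$ be the section defining $D$. We have shown that $\mathcal R/(x_0)=\C[u,v]^\Gamma$. Lifting the three generators and the relation gives
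\[
\mathcal R=\C[x_0,x_1,x_2,x_3]/(f+x_0\tilde g)
\]
for some $\tilde g$ homogeneous of weight $d-1$.

The four generators have no common zero. Also $D$ is positive on every curve of $\bar X$, since $D^2>0$ and $X$ contains no compact curves. So the generators define a finite map, $D$ is ample, and $\bar X=\operatorname{Proj}\mathcal R=\bar X_g$ with $g=\tilde g|_{x_0=1}$. The orbifold structures agree, since both are given by the $\C^*$-action on the total space of $\mathcal O(-D)$ minus its zero section. By construction the isomorphism is the identity on $D$ and $\mathcal N$. The quotient $\Omega'/\Omega_g$ is a holomorphic function on $\bar X$ which equals one on $D$, so it is one.
\end{proof}

Combining the three steps, we obtain the following.

\begin{thm}\label{connect}
Let $\omega$ be an ALE triple such that $[\omega_1]$ is non-zero on every root. There is an orbifold diffeomorphism $\Psi:\bar X\to\bar X_1$, equal to the identity on $D$ and on $\mathcal N$, and an ALE path from $\omega$ to a triple whose first two forms are the real and imaginary parts of $\Psi^*\Omega_1$. Here $X_1=\{f+1=0\}$.
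\end{thm}
\begin{proof}
By Lemmas \ref{truncate} and \ref{local} and Proposition \ref{integrable}, we may start from $(\re\Omega',\im\Omega',\omega_3')$. Let $g(\tau)$ be a path in $V^*$ from the polynomial of Lemma \ref{pinkham} to $1$. The $\bar X_{g(\tau)}$ form a proper smooth family of orbifolds. By a partition of unity, we can lift $\partial_\tau$ to a vector field on the total space whose flow is the identity on $D$ and on $\mathcal N$. This gives diffeomorphisms $\Psi_\tau:\bar X\to\bar X_{g(\tau)}$, starting with the isomorphism of Lemma \ref{pinkham}.

Near a point of $D$ there are holomorphic uniformizing coordinates $(\zeta',t')$ on $\bar X_{g(\tau)}$, depending smoothly on $\tau$, in which $\Psi_\tau$ has the form of Lemma \ref{decay}(2) and
\[
\Omega_{g(\tau)}=(1+O(t'))\,d\zeta'\wedge d(1/t').
\]
Hence $\Psi_\tau^*\Omega_{g(\tau)}$ is asymptotic to $\Omega^\circ$, uniformly in $\tau$. In particular, $\omega_3'$ tames the corresponding complex structures outside a compact set.

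Let $\kappa$ be an orbifold K\"ahler form on $\PP(d_1,d_2,d_3,1)$. The forms $\Psi_\tau^*\kappa$ are positive and tend to zero at infinity. So for large $N$ the forms $\omega_3'+N\Psi_\tau^*\kappa$ complete $\Psi_\tau^*\Omega_{g(\tau)}$ to an ALE path. We reach its starting point by moving the third form linearly. Put $\Psi=\Psi_1$.
\end{proof}

\section{Donaldson's Conjecture for ALE Manifolds}\label{s5}

\begin{thm}\label{main}
Every ALE triple $\omega$ on $X$ is joined, by an ALE path with constant period, to a hyperK\"ahler triple. The latter is the pull-back by a diffeomorphism of one of Kronheimer's triples, or of the flat triple on $\C^2$ if $\Gamma$ is trivial.
\end{thm}

\subsection{Proof for Non-Trivial Groups}

The period $p$ of $\omega$ is regular by Theorem \ref{periods}. After a rotation, we may assume that $[\omega_1]$ is non-zero on every root. Choose one of Kronheimer's triples $\tilde\omega$ on $X_\Gamma$ whose first class has the same property.

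Apply Theorem \ref{connect} to both triples. We get diffeomorphisms $\Psi:\bar X\to\bar X_1$ and $\tilde\Psi:\bar X_\Gamma\to\bar X_1$. The composition $\Phi=\tilde\Psi^{-1}\Psi$ is the identity on $D$ and on $\mathcal N$. By Lemma \ref{decay}(2), it pulls ALE paths on $X_\Gamma$ back to ALE paths on $X$. Thus both $\omega$ and $\Phi^*\tilde\omega$ are joined to triples with $\Omega=\Psi^*\Omega_1$. The third forms of these two triples tame the same complex structure, since they do so near infinity. Joining them by a segment, we obtain an ALE path from $\omega$ to $\Phi^*\tilde\omega$.

The class $(\Phi^{-1})^*p$ is regular, and the regular classes form a connected set. By Theorem \ref{kronheimer}, an ALE path joins $\tilde\omega$ to one of Kronheimer's triples $\omega^K$ with this period. So $\omega$ and $\Phi^*\omega^K$ have the same period and are joined by an ALE path. Proposition \ref{correct} finishes the proof. \qed

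\subsection{Proof for the Trivial Group}

Now $H_2(X)=0$, so there are no periods. We may assume that $\omega$ is flat at infinity. Compactify the end inside $\PP^1\times\PP^1$, by adding the spheres $S=\{v=\infty\}$ and $F=\{u=\infty\}$. They form a basis of $H_2(\hat X;\Z)$, we have $K=-2S-2F$, and $J$ is tamed as in Lemma \ref{tamed}.

The class $F$ is non-negative on all $J$-holomorphic curves, and $(K-F)\cdot F<0$. By Theorem \ref{taubes}, every point lies on a $J$-divisor of class $F$. Its components are orthogonal to $F$, hence multiples of $F$, so it is a single embedded sphere. As in Proposition \ref{ruling}, we obtain a smooth sphere bundle $\pi:\hat X\to S$. Its fibre $L_b$ is $\{u=b\}$ for large $|b|$.

The proof of Lemma \ref{affine} applies with $U=\C$, $\zeta=u$ and $s=v$. It gives a diffeomorphism $\Phi=(b,W):X\to\C^2$ with $\re\Phi^*\Omega^\circ=\omega_1$. The functions $b-u$ and $W-v$ vanish for large $|u|$. They are smooth near $S$ and vanish on $S$. So their differentials tend to zero at infinity, and $\Phi^*\omega^\circ$ is an ALE triple.

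By Lemma \ref{linear}(1), the segment $\Omega(\tau)$ from $\Omega$ to $\Phi^*\Omega^\circ$ consists of definite pairs. Choose a compact set $Z$ outside which $\omega_3$ is at least half of the Euclidean area form on the complex lines of every $J(\tau)$. Let $\sigma\geq0$ be a compactly supported $2$-form on $\C$ which is positive on $\pi(Z)$. By Lemma \ref{linear}(2), there is an $N$ such that $\omega_3+N\pi^*\sigma$ tames every $J(\tau)$ on $Z$.

This time $\pi^*\sigma$ does not decay, so we cut it off. Let $\mu$ be a bounded primitive of $\sigma$, and let $\chi\geq0$ be a compactly supported function equal to one near $0$. The form
\[
\theta=d\big(\chi(|\Phi|/\rho)\,\pi^*\mu\big)=\chi(|\Phi|/\rho)\,\pi^*\sigma+O(1/\rho)
\]
has compact support, and for large $\rho$ it equals $\pi^*\sigma$ on $Z$. Its first term is non-negative on the complex lines of every $J(\tau)$. So for large $\rho$ the form $\omega_3+N\theta$ tames every $J(\tau)$ on all of $X$. The required path consists of three segments: we move $\omega_3$ to $\omega_3+N\theta$, then $\Omega$ to $\Phi^*\Omega^\circ$, and finally $\omega_3+N\theta$ to $\Phi^*\omega_3^\circ$. \qed

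\end{document}
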